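# Homotopy types of Milnor fibers over general bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Orgogozo, conjectured by Deligne, the étale cohomology of the Milnor tubes of a morphism of finite type $f:X\to S$ becomes constructible and compatible with base change after a modification of $S$. We prove the non-abelian form of this result. A single modification works for the whole prime-to-$p$ étale homotopy types of the Milnor tubes, hence for their fundamental groups, and there is a similar statement for constructible sheaves of spaces. It follows that a bounded family of singularities, in any characteristic, has only finitely many prime-to-$p$ homotopy types of Milnor fibers and of links. The proof rests on the local contractibility of Kummer towers over toric morphisms. We end with a Künneth formula and a join theorem for tame Thom–Sebastiani sums.

**Contents**

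0. Introduction
1. Review of étale sheaves of spaces
2. Non-abelian nearby cycles
3. Interlude: toric morphisms
4. The modification theorem
5. Application to finiteness of homotopy types
6. Products and joins

## 0. Introduction

Let $f:X\to S$ be a morphism of complex analytic spaces and $x$ a point of $X$. When $S$ is a disc, the nearby fibers cut out in a small ball around $x$ a space with a well defined homotopy type, the Milnor fiber [Mi]. When $\dim S>1$ this is no longer so, as the blow-up of a point in the plane shows. Sabbah [Sab] proved that a good theory is restored by blowing up the base.

For a morphism of schemes, balls are replaced by strict localizations. If $x$ is a geometric point of $X$ with image $s$, and $t$ is a geometric point of $S_{(s)}$, the *Milnor tube* and the *Milnor fiber* are
$$N(x,t)=X_{(x)}\times_{S_{(s)}}S_{(t)},\qquad M(x,t)=X_{(x)}\times_{S_{(s)}}t. \tag{0.1}$$
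A base change $T\to S$ and a lift $(x',t')$ of $(x,t)$ give a morphism
$$N(x',t')\to N(x,t). \tag{0.2}$$
Deligne conjectured an étale analogue of Sabbah's theorem, and Orgogozo proved it ([O2], 2.1, 8.1). For a given constructible sheaf of $\mathbf Z/n$-modules, with $n$ invertible on $S$, there is a modification of $S$ after which the cohomology of the tubes is constructible and the maps (0.2) induce isomorphisms on it. Ito [It] showed that, for constant coefficients, the modification giving base change can be chosen independently of $n$; see also [O3] for uniform stratifications.

These results concern abelian cohomology. It is natural to ask whether they hold for the homotopy type, which is the object that Milnor studied. Non-abelian versions of several other theorems are available: proper and smooth base change for sheaves of spaces ([C], [HHW]), and Gabber's finiteness theorem for stacks ([ILO], XXI). For prime-to-$p$ fundamental groups, Orgogozo [O1] studied specialization and products, and Bhatt, Gabber and Olsson ([BGO], §4) compared the local fundamental group of a complex singularity with those of its reductions modulo large primes. We know of no non-abelian version of the modification theorem, even for torsors under one finite group. It does not follow formally from the abelian one. One must show that the coverings of a Milnor tube do not change under (0.2), and then control the cohomology of infinitely many of them at once.

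Write $p$ for the characteristic of the point $x$. Our main result is the following (see 4.1 for the precise statement).

**Theorem.** *Let $f:X\to S$ be a morphism of finite type, with $S$ noetherian. After a modification of $S$, all the morphisms (0.2) and all the morphisms $M(x,t)\to N(x,t)$ induce equivalences of prime-to-$p$ étale homotopy types. Moreover, there are stratifications of $X$ and $S$ along which these homotopy types are invariant under specialization of $x$ and of $t$. The analogous statement holds with coefficients in any constructible sheaf of spaces whose homotopy groups have orders invertible on $S$.*

The prime $p$ has to be excluded: in characteristic $p$, the Milnor fibers of a smooth morphism can have Artin–Schreier coverings, which a base change can remove.

Over $\mathbf C$, an algebraic family has finitely many topological types, for instance by semi-algebraic triviality [Ha]. The theorem gives a substitute in every characteristic (5.1, 5.3).

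**Corollary.** *Given $n$ and $d$, there is an integer $r$ with the following property. Fix a characteristic $p$, and consider the subschemes of $\mathbf A^n$ defined by equations of degree $\le d$ over algebraically closed fields of characteristic $p$. These schemes, their links at closed points, and the Milnor fibers of the functions of degree $\le d$ on them have at most $r$ prime-to-$p$ homotopy types.*

In particular, only finitely many prime-to-$p$ local fundamental groups occur at the closed points of a given variety. There is a similar statement for Milnor fibers over valuation rings of any rank, including those of mixed characteristic. We also show (6.3, 6.4) that the Milnor fiber of $f_1\oplus f_2$ is the join of those of $f_1$ and $f_2$, as in the complex case ([ST], [Sak]). This requires a tameness condition, which holds when $p$ is large with respect to the degrees.

The proof has three parts: (a) log smooth alterations, due to de Jong, Illusie and Temkin, reduce it to toric morphisms; (b) after extraction of all prime-to-$p$ roots of the monomials, a toric morphism has contractible Milnor fibers over every base; (c) the constant sheaf is recovered from these Kummer towers by finite limits and filtered colimits. The use of Kummer towers comes from logarithmic étale cohomology (see [I1], and [N] for nearby cycles over a trait). The idea of testing local acyclicity on absolutely integrally closed valuation rings is that of [BM] and [HS], and the passage from alterations to modifications is that of [O2].

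Sections 1 and 2 contain the formal preliminaries. Parts (b) and (c) are carried out in §3, and the theorem is proved in §4. The applications occupy §5 and §6.

*Conventions*: Schemes are quasi-compact and separated. Geometric points are spectra of algebraically closed fields. We write *a.i.c.* for absolutely integrally closed; the local rings of an a.i.c. domain are strictly henselian. A stratification is a finite partition into constructible locally closed subsets. A modification of $S$ is a proper surjective morphism that is an isomorphism over a dense open subscheme of $S_{\rm red}$. We denote by $p'$ the set of primes different from $p$.

## 1. Review of étale sheaves of spaces

**1.1.** Let $\Sigma$ be a set of primes. A space is *$\Sigma$-finite* if it is truncated, has finitely many components, and has homotopy groups that are finite of order divisible only by primes in $\Sigma$. The letter $A$ always denotes such a space, or the constant sheaf it defines.

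By a *sheaf* we mean a truncated étale sheaf of spaces. Filtered colimits of sheaves are always taken with a uniform bound on the truncation. A sheaf is *$\Sigma$-constructible* if it is locally constant with $\Sigma$-finite values on the strata of some stratification. It is *$\Sigma$-torsion* if it is a filtered colimit of such sheaves. The $\Sigma$-torsion sheaves are stable under finite limits and filtered colimits.

The functor $A\mapsto\Gamma(Z,A)$ is represented by a pro-$\Sigma$-finite space $h(Z)$, the $\Sigma$-completion of the étale homotopy type of $Z$ ([AM], [HHW]). A morphism of schemes is a *$\Sigma$-equivalence* if it induces an equivalence on $h$. A scheme is *$\Sigma$-contractible* if $h(Z)$ is a point.

**1.2.** We use the following results; see [BGH], [HHW].

(a) Equivalences of sheaves are detected on geometric stalks. Sections commute with filtered colimits of sheaves, and with cofiltered limits of schemes with affine transition maps. The $n$-truncated $\Sigma$-constructible sheaves are compact among $n$-truncated sheaves.

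(b) Direct images of $\Sigma$-torsion sheaves by proper morphisms commute with all base changes ([C], [HHW]). By (a), the same holds for integral morphisms.

(c) If the primes of $\Sigma$ are invertible, direct images of $\Sigma$-torsion sheaves commute with pro-smooth base change. In particular, $h$ is invariant under extensions of algebraically closed ground fields.

(d) The functor $\Gamma(-,A)$ satisfies hyperdescent for the v-topology. Together with (b), this gives $\mathcal F=\operatorname{Tot}\varepsilon_{\bullet*}\varepsilon_\bullet^*\mathcal F$ for a $\Sigma$-torsion sheaf $\mathcal F$, when $\varepsilon_\bullet$ is a proper hypercovering or the Čech nerve of an integral surjection. If $\mathcal F$ is $n$-truncated, this totalization is a finite limit involving only the terms of degree $\le n+1$.

Every scheme has a v-hypercovering by affine schemes whose connected components are spectra of a.i.c. valuation rings ([BM], §3). On such a scheme one can compare two direct images to the profinite set of components stalk by stalk. So (a) and (d) give:

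(e) If $Z_V$ is $\Sigma$-contractible for every a.i.c. valuation ring $V$ over $Y$, then $Z\to Y$ is a $\Sigma$-equivalence.

Finally, the constant sheaf on a finite union of closed subschemes is the finite limit of the constant sheaves on their intersections, as one checks on stalks.

**Lemma 1.3.** *A $\Sigma$-constructible sheaf $\mathcal F$ on $Z$ is obtained by finite limits from sheaves $\pi_*A$, with $\pi:Z'\to Z$ finite.*

*Proof.* The class of sheaves so obtained is stable under inverse images and finite direct images. We may assume that $Z$ is noetherian and that the lemma holds for the restrictions of $\mathcal F$ to proper closed subsets.

Let $\pi_+:Z^+\to Z$ be the disjoint union of the absolute integral closures of the irreducible components. On a component of $Z^+$, the direct image of a constant sheaf from the generic point is constant. We therefore have a map $\pi_+^*\mathcal F\to\mathcal A$, with $\mathcal A$ constant on each component, which is an equivalence at the generic points. By compactness it descends to a map $\pi^*\mathcal F\to\mathcal A$ on a finite surjective $\pi:Z'\to Z$. This map is an equivalence outside the inverse image $i:Y\hookrightarrow Z'$ of a nowhere dense closed subset of $Z$. On stalks one sees that
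$$\pi^*\mathcal F=\mathcal A\times_{i_*i^*\mathcal A}i_*i^*\pi^*\mathcal F .$$
So $\pi^*\mathcal F$ is in our class, and so is $\mathcal F$ by 1.2 (d). ∎

**Lemma 1.4.** *Direct images of $\Sigma$-torsion sheaves are $\Sigma$-torsion.*

*Proof.* By 1.3 and 1.2 (a), (d), it suffices to treat $g_*A$ for $g:Z\to Y$, where $Z$ is affine and its components are spectra of a.i.c. valuation rings. Factor $g$ as $Z\to Z'\xrightarrow{\pi}Y$, with $Z'$ the normalization of $Y$ in $Z$. Normalization commutes with étale base change, so $Z\times_{Z'}Z'_{(z)}$ is nonempty and connected for each geometric point $z$. It is affine and pro-étale over $Z$. Hence it is the spectrum of a localization of an a.i.c. valuation ring, and is strictly local. Thus $g_*A=\pi_*A$, which is $\Sigma$-torsion because $\pi$ is integral. ∎

**Lemma 1.5.** (1) *A scheme is $\Sigma$-contractible if it is nonempty and connected, has no nontrivial torsor under a finite $\Sigma$-group, and has no higher cohomology with coefficients in $\mathbf Z/\ell$ for $\ell\in\Sigma$.*

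(2) *Let $Z'\to Z$ be a morphism of schemes of $\Sigma$-cohomological dimension $\le n$, with $n\ge2$. If $\Gamma(Z,A)\to\Gamma(Z',A)$ is an equivalence for all $n$-truncated $A$, then it is one for all $A$.*

(3) *If $Z$ is proper over an algebraically closed field and $\mathcal F$ is $\Sigma$-constructible, then $\Gamma(Z,\mathcal F)$ is $\Sigma$-finite.*

(4) *A sheaf on a noetherian scheme is $\Sigma$-constructible if its stalks are $\Sigma$-finite and its specialization maps along the strata of some stratification are equivalences.*

*Proof.* By Postnikov towers, every $A$ is obtained by finite limits and retracts from finite sets, spaces $BG$, and homotopy quotients $K(\pi,i)_{hG}$. Here $G$ is a finite $\Sigma$-group acting on a finite abelian $\Sigma$-group $\pi$. The fiber of $\Gamma(Z,K(\pi,i)_{hG})\to\Gamma(Z,BG)$ over a torsor $P$ has homotopy groups $H^{i-q}(Z,\pi_P)$. This gives (1).

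In (2), the case $i=n$ shows that the cohomology groups of $\pi_P$ on $Z$ and $Z'$ agree in degrees $\le n$, hence in all degrees.

In (3), we may assume by 1.3 that $\mathcal F$ is constant. We then use the finite generation of the fundamental group and the finiteness of cohomology.

For (4), work on one stratum. By compactness, a stalk $A=\mathcal F_z$ maps to $\mathcal F$ on a connected étale neighborhood of $z$. This map is an equivalence at $z$. It is therefore one everywhere, since any two points are linked by a chain of specializations and generizations. ∎

**1.6.** Let $Z$ be a scheme over a strictly local scheme on which $\Sigma$ is invertible, and let $u_1,\dots,u_r$ be units on $Z$. We say that $Z$ is a *$\Sigma$-torus with coordinates $u_i$* if the scheme obtained by adjoining compatible $n$-th roots of the $u_i$, for all $n$ with prime factors in $\Sigma$, is $\Sigma$-contractible. Then $h(Z)=B\mathbf Z_\Sigma(1)^r$, and $\Gamma(Z,A)$ is $\Sigma$-finite. A morphism of $\Sigma$-tori that preserves the coordinates is a $\Sigma$-equivalence. We need two examples.

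(a) Let $(Z,\mathcal M)$ be a strictly local log regular scheme on which $\Sigma$ is invertible. The open subscheme where $\mathcal M$ is trivial is a $\Sigma$-torus, and any lift of a basis of $\mathcal M^{gp}/\mathcal O^*$ at the closed point is a system of coordinates. This follows from 1.5 (1) and the logarithmic purity theorems for cohomology and for coverings ([I1], 7.4, 7.6).

(b) If $Z$ is a $\Sigma$-torus, so is $Z\times\mathbf G_m$. Indeed, the Kummer tower of $\mathbf G_m$ is $\Sigma$-contractible over an algebraically closed field. By 1.2 (c) it is so over an a.i.c. valuation ring, and 1.2 (e) applies.

## 2. Non-abelian nearby cycles

**2.1.** Let $f:X\to S$ be any morphism and $\mathcal F$ a $\Sigma$-torsion sheaf on $X$. A *test scheme* is a strictly local $S$-scheme $T$ on which the primes of $\Sigma$ are invertible. For a geometric point $x$ of the closed fiber of $X_T$, let $\psi_x(\mathcal F)$ be the direct image of $\mathcal F$ by $(X_T)_{(x)}\to T$. With the notation (0.1) for $X_T\to T$, we have
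$$\psi_x(\mathcal F)_t=\Gamma(N(x,t),\mathcal F). \tag{2.1.1}$$
These are the restrictions of the nearby cycles to the local sections of the vanishing topos (cf. [I2], 1.12). That topos will not be needed.

**Definition 2.2.** The sheaf $\mathcal F$ is *good* if the base change map $g^*\psi_x(\mathcal F)\to\psi_{x'}(\mathcal F)$ is an equivalence for every local morphism $g:T'\to T$ of test schemes and every $x'$ with image $x$.

It is *adapted* to a stratification of $S$ if it is good and, in addition, the map $\psi_x(\mathcal F)_t\to\psi_x(\mathcal F)_{t_1}$ is an equivalence for every specialization $t_1\to T_{(t)}$ between points lying over the same stratum.

Take for $T'$ the absolute integral closure of the closure of $t$. We see, using 1.2 (c), that a good sheaf satisfies
$$\Gamma(N(x,t),\mathcal F)\xrightarrow{\sim}\Gamma(M(x,t),\mathcal F). \tag{2.2.1}$$

Both properties are étale local on $X$. They are stable under base change, finite limits and filtered colimits. If $f$ factors through a closed subscheme $S_0$ that is a union of strata, they hold over $S$ as soon as they hold over $S_0$.

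**Proposition 2.3.** (1) *Let $\varepsilon:Y\to X$ be proper or integral. If a sheaf $\mathcal F$ on $Y$ is good (resp. adapted), so is $\varepsilon_*\mathcal F$.*

(2) *Let $S_1\to S$ be integral and surjective. If the inverse image of $\mathcal F$ on $X_{S_1}$ is good (resp. adapted to the induced stratification), so is $\mathcal F$.*

*Proof.* (1) Let $j_t:Y_{T_{(t)}}\to Y_T$ be the projection. By 1.4 and proper base change,
$$\psi_x(\varepsilon_*\mathcal F)_t=\Gamma(Y_x,j_{t*}\mathcal F). \tag{2.3.1}$$
The stalk of $j_{t*}\mathcal F$ at a geometric point $y$ of $Y_x$ is $\psi_y(\mathcal F)_t$. So the maps in 2.2 are induced by stalkwise equivalences on $Y_x$ or $Y_{x'}$. Passing from $Y_x$ to $Y_{x'}$ does not change sections, by 1.2 (b).

(2) Put $T_m=T\times_S(S_1/S)^{m+1}$. Let $\mathcal K_m$ be the direct image of $\mathcal F$ by $(X_T)_{(x)}\times_TT_m\to T_m$. By descent, $\psi_x(\mathcal F)$ is a finite limit of the direct images of the $\mathcal K_m$ on $T$. The connected components of $T_m$ are strictly local, with purely inseparable residue extensions. The restriction of $\mathcal K_m$ to one of them is thus of the form $\psi_{x_1}(\mathcal F)$, for a test scheme over $S_1$. So $\mathcal K_m$ commutes with the base change $T'\to T$, and so does $\psi_x(\mathcal F)$ by 1.2 (b).

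Now let $t_1\to T_{(t)}$ be a specialization, and let $T'$ be the absolute integral closure of the closure of $t_1$. The specialization lifts to $T'$, and $T'\to S$ lifts to $S_1$. This gives the assertion on adapted sheaves. ∎

**Proposition 2.4.** *Assume that all the Milnor fibers of $X_T\to T$, for all test schemes $T$, are $\Sigma$-contractible. Then $(X_T)_{(x)}\times_TY\to Y$ is a $\Sigma$-equivalence for every $T$-scheme $Y$. In particular $\psi_x(A)=A$, and $A$ is adapted to the trivial stratification.*

*Proof.* By 1.2 (e) we may take $Y=\operatorname{Spec}V$, with $V$ an a.i.c. valuation ring. Let $\eta$ be its generic point and $j:X_\eta\to X_V$. The stalks of $j_*A$ are the sections of $A$ on Milnor fibers over the localizations of $V$, so $j_*A=A$. The scheme $(X_T)_{(x)}\times_TY$ is pro-étale over $X_V$. Hence
$$\Gamma((X_T)_{(x)}\times_TY,A)=\Gamma((X_T)_{(x)}\times_T\eta,A)=A. \qquad ∎$$

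## 3. Interlude: toric morphisms

**3.1.** A *toric datum* is an injective saturated homomorphism $P\to Q$ of fine saturated monoids, such that $P^{gp}$ and $Q^{gp}/P^{gp}$ are free. Here "saturated" means that the homomorphism is integral and that its pushouts to saturated monoids are saturated.

We recall the following properties ([Ts]; [Og], I.4.6, I.4.8). The map $\mathbf Z[P]\to\mathbf Z[Q]$ is flat. If $F$ is a face of $Q$ and $G=F\cap P$, then $G\to F$ is a toric datum, $P^{gp}\cap F^{gp}=G^{gp}$, and $Q^{gp}/(P^{gp}+F^{gp})$ is free.

Given a multiplicative map $\alpha:P\to\Gamma(S,\mathcal O_S)$, put
$$X=S\otimes_{\mathbf Z[P]}\mathbf Z[Q]. \tag{3.1.1}$$
Let $O\subset X$ be the open subscheme where all of $Q$ is invertible. For $F$ and $G$ as above, let $X_F\subset X$ and $S_G\subset S$ be the zero loci of $Q-F$ and $P-G$. Then $X_F\to S_G$ is the morphism (3.1.1) attached to $G\to F$.

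For points $x\in X$ and $s\in S$, let $F_x\subset Q$ and $G_s\subset P$ be the faces of elements that do not vanish there. We stratify $S$ according to the value of $G_s$.

**Lemma 3.2.** *Let $T$ be a test scheme, $x$ a geometric point of the closed fiber of $X_T$, and $t$ a geometric point of $T$ with $G_t=P$. Let $q_1,\dots,q_r\in Q^{gp}$ lift a basis of $Q^{gp}/(P^{gp}+F_x^{gp})$. Then $M(x,t)\times_XO$ is a $\Sigma$-torus with coordinates $q_i$.*

*Proof.* By a limit argument we may assume that $S=T$ is a strict localization of a scheme of finite type over $\mathbf Z$. For a $T$-scheme $Y$ on which $\alpha(P)$ is invertible, consider
$$(\mathrm{pr},q_1,\dots,q_r):X_{(x)}\times_XO_Y\to Y\times\mathbf G_m^r. \tag{3.2.1}$$
We have to show that this is a $\Sigma$-equivalence for $Y=t$. Now $t$ is the limit of the $T$-schemes of finite type to which it maps. By de Jong's theorem [dJ], the schemes $Y=T_1-\Delta$ are cofinal among these, where $T_1$ is regular and proper over $T$, $\Delta$ is a strict normal crossings divisor, and $\alpha(P)$ is invertible on $Y$. So it suffices to treat such a $Y$.

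Consider $v:O_Y\to X_{T_1}$ and $w:Y\times\mathbf G_m^r\to T_1$. Let $E$ be the geometric closed fiber of the proper morphism $X_{(x)}\times_TT_1\to X_{(x)}$. By proper base change, the sections of $A$ on the source of (3.2.1) are $\Gamma(E,v_*A)$, and those on the target are $\Gamma(E,w_*A|_E)$. It remains to compare these two sheaves at a geometric point $x'$ of $E$.

Let $B$ be the strict localization of $T_1$ at the image of $x'$, and let $z_1,\dots,z_e$ be equations of the branches of $\Delta$ there. Write $\alpha(a)=u(a)z^{\beta(a)}$, with $\beta:P\to\mathbf N^e$ and $u:P^{gp}\to\mathcal O(B)^*$. We can extend $u$ to $Q^{gp}$ and rescale the monomials. This identifies $X_B$ with $B\otimes_{\mathbf Z[\mathbf N^e]}\mathbf Z[Q']$, where $Q'=\mathbf N^e\oplus_PQ$ is fine and saturated.

Thus $X_B$ is log smooth over $B$, hence log regular ([K], 8.2). Its characteristic group at $x'$ is an extension of $Q^{gp}/(P^{gp}+F_x^{gp})$ by $\mathbf Z^e$. By 1.6, both $(X_B)_{(x')}\times_{X_{T_1}}O_Y$ and $(B-\Delta)\times\mathbf G_m^r$ are $\Sigma$-tori with coordinates $z_1,\dots,z_e,q_1,\dots,q_r$. So the two stalks agree. ∎

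**3.3.** Let $n$ run through the positive integers with prime factors in $\Sigma$. Put $P_n=\frac1nP$ and $P_\infty=\bigcup_nP_n$, and similarly for $Q$ and its faces.

In 3.3–3.5 we assume that $\Sigma$ is invertible on $S$, that $S$ carries compatible primitive $n$-th roots of unity, and that $\alpha$ is extended to $P_\infty$. Put
$$X_n=S\otimes_{\mathbf Z[P_n]}\mathbf Z[Q_n],\qquad X_\infty=\varprojlim X_n .$$
Define $X_{F,\infty}$ in the same way, and let $\pi_F:X_{F,\infty}\to X$ be the projection. It is an integral morphism.

**Proposition 3.4.** *For every test scheme $T$, the Milnor fibers of $(X_\infty)_T\to T$ are $\Sigma$-contractible.*

*Proof.* Let $M=M(x,t)$ be one of them, and let $O_\infty\subset X_\infty$ be the inverse image of $O$.

Suppose first that $G_t=P$. By 3.2, applied to the data $P_n\to Q_n$, the scheme $M\times_{X_\infty}O_\infty$ is a limit of $\Sigma$-tori with coordinates $q_i/n$. It is therefore $\Sigma$-contractible. The same statement for the base $t$, at all points of $(X_\infty)_t$, shows that the direct image of $A$ by $(O_\infty)_t\to(X_\infty)_t$ is $A$. Since $M$ is pro-étale over $(X_\infty)_t$, it is $\Sigma$-contractible too.

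In general, $M$ is the union of the closed subschemes $M_F=M\times_{X_\infty}X_{F,\infty}$, where $F$ runs through the faces with $F\supset F_x$ and $F\cap P=G_t$. This family of faces is stable under intersection. It is nonempty, because $M$ is nonempty by flatness. Each $M_F$ is $\Sigma$-contractible by the first case. Hence so is $M$. ∎

Fix $A$ and put $\mathcal E_F=\pi_{F*}A$. Let $\mathcal C$ be the smallest class of sheaves on $X$ that contains the $\mathcal E_F$ and is stable under finite limits and filtered colimits.

**Lemma 3.5.** *The constant sheaf $A$ belongs to $\mathcal C$.*

*Proof.* The character group $\Gamma_n$ of $Q_n^{gp}/(Q^{gp}+P_n^{gp})$ acts on $X_n$ over $X$. Let $y$ be a geometric point of $X$, and put $F=F_y$ and $G=F\cap P$. Since $F^{gp}/G^{gp}$ is free, the points of $X_n$ above $y$ form a torsor under the character group of $F_n^{gp}/(F^{gp}+G_n^{gp})$. This group is a quotient of $\Gamma_n$, because $F^{gp}/G^{gp}$ is a direct summand of $Q^{gp}/P^{gp}$ (3.1). So $X_n\to X$ is surjective, and $\Gamma_n$ is transitive on its geometric fibers. An element $\gamma$ fixes a point above $y$ exactly when it is trivial on $F_n$. Thus its fixed locus is the inverse image of a union of subschemes $X_F$.

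It follows that $X_\infty\times_X(X_n/X)^m$ is covered by finitely many closed copies of $X_\infty$, the graphs of the elements of $\Gamma_n^m$. Their intersections are set-theoretically unions of subschemes $X_{F,\infty}$. So the direct image of $A$ from this scheme lies in $\mathcal C$. Passing to the colimit over $n$, the same holds for each term of the Čech nerve of $X_\infty\to X$. We conclude by 1.2 (d). ∎

**Definition 3.6.** A morphism $X\to S$ of finite presentation is *toroidal* if, étale locally on $X$, it is étale over a scheme (3.1.1), with $\alpha$ defined on an open subscheme of $S$. A closed subset $D\subset X$ is *monomial* if these charts can be chosen so that $D$ is the zero locus of a subset of $Q$ in each of them.

**Proposition 3.7.** *Let $X\to S$ be toroidal and $i:D\hookrightarrow X$ monomial. There is a stratification of $S$ with the following properties, for all $\Sigma$ and all $A$.*

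(1) *The sheaf $A$ is adapted.*

(2) *Let $T$ be a test scheme that is an a.i.c. domain, with generic point $\eta$, and let $j:X_\eta\to X_T$. Then $i_*i^*j_*A$ is adapted to the induced stratification of $T$.*

(3) *The restriction of $j_*A$ to the closed fiber of $X_T$ is $\Sigma$-constructible.*

*Proof.* Take finitely many charts, and a common refinement of the stratifications of 3.1. The assertions are then local, so we may assume that $X$ is given by (3.1.1). We may invert $\Sigma$ on $S$. By 2.3 (2) we may also make the assumptions of 3.3; note that $T$ in (2) lifts to any integral surjective covering of $S$.

By 3.4, 2.4 and 2.3 (1), each $\mathcal E_F$ is adapted. So all sheaves in $\mathcal C$ are adapted, and (1) follows from 3.5.

For (2) we may take $S=T$. By 3.4, $j_*j^*\mathcal E_F$ is $\mathcal E_F$ if $G_\eta\subset F$, and it is the final sheaf otherwise. Moreover $i_*i^*\mathcal E_F$ is a finite limit of sheaves $\mathcal E_{F'}$. Hence $\mathcal C$ is stable under $j_*j^*$ and $i_*i^*$, which gives (2).

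For (3), stratify the closed fiber according to $F_x$. Over each stratum, the $\pi_F$ are limits of finite étale coverings, up to universal homeomorphisms. So the specialization maps of any sheaf of $\mathcal C$ along these strata are equivalences. By 1.5 (4), it remains to see that $\Gamma(M,A)$ is $\Sigma$-finite for $M=M(x,\eta)$.

Let $F_0$ be the smallest face containing $F_x$ and $G_\eta$, and put $M_0=M\times_XX_{F_0}$. By the computation just made, $\Gamma(M,\mathcal E_F)$ is $\Gamma(\pi_Q^{-1}(x),A)$ if $F\supset F_0$, and is a point otherwise. Since $\Gamma(M_0,\mathcal E_F)=\Gamma(M,\mathcal E_{F\cap F_0})$, restriction from $M$ to $M_0$ is an equivalence for each $\mathcal E_F$, hence for $A$. All elements of $F_0$ are invertible on the nonempty scheme $M$. So $M_0$ is a $\Sigma$-torus, by 3.2 applied to $F_0\cap P\to F_0$. ∎

## 4. The modification theorem

**Theorem 4.1.** *Let $f:X\to S$ be of finite type, with $S$ noetherian. After replacing $S$ by a modification and $X$ by its base change, there are stratifications $(S_\beta)$ of $S$ and $(X_\alpha)$ of $X$ such that, for every $\Sigma$, every constant $\Sigma$-finite sheaf $\mathcal F$ has the following properties.*

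(i) *$\mathcal F$ is good, and adapted to $(S_\beta)$.*

(ii) *The sheaves $\psi_x(\mathcal F)$ are $\Sigma$-constructible.*

(iii) *Let $x_1\to X_{(x)}$ be a specialization within one stratum $X_\alpha$, with $\Sigma$ invertible at $x$, and let $t$ be a geometric point of $S_{(f(x_1))}$. Then $\Gamma(N(x,t),\mathcal F)\to\Gamma(N(x_1,t),\mathcal F)$ is an equivalence.*

*Given a set $\Sigma$ and a $\Sigma$-constructible sheaf $\mathcal F$ on $X$, one can arrange that (i)–(iii) also hold for $\mathcal F$.*

The geometric input consists of two results.

(a) ([Te], 1.2.9, extending [dJ] and [ILO], X 3.5.) Let $Z_0\to S_0$ be a dominant morphism of integral schemes of finite type over $\mathbf Z$, and let $D_0\subsetneq Z_0$ be closed. There are projective alterations $Z_1\to Z_0$ and $S_1\to S_0$ with regular sources, a compatible morphism $Z_1\to S_1$, and strict normal crossings divisors making it log smooth. The divisor on $Z_1$ is the union of the inverse images of $D_0$ and of the divisor on $S_1$.

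(b) ([IKN], A.4.4; see also [AK] and [Og], I.4.9, III.2.6.) Consider a morphism of quasi-compact fs log schemes whose target has a chart $P$. It becomes saturated after an fs base change given by a log blow-up of $P$, followed on each chart by a Kummer extension.

Call an $S$-scheme *elementary* if it is a finite disjoint union of schemes that are toroidal over finitely presented closed subschemes of $S$. Proposition 3.7 extends at once to elementary schemes.

**Proposition 4.2.** *Let $S$ be integral and of finite type over $\mathbf Z$, let $X\to S$ be of finite type, $D\subset X$ closed, and $m\ge0$. There are an alteration $S'\to S$ and an open covering of $S'$ such that, for each member $U$, the scheme $X_U$ has a proper hypercovering whose terms of degree $\le m$ are elementary over $U$, with monomial inverse images of $D$.*

*Proof.* Let $V$ be a valuation ring of an algebraic closure $\bar K$ of the function field of $S$, having a center on $S$. It has finite rank. We first cover a finitely presented $V$-scheme $Y$ over $X$ by an elementary one.

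The scheme $Y$ has finitely many irreducible components. Let $Z$ be one of them, with its reduced structure. It is flat of finite type over a quotient domain $W=V/\mathfrak p$, hence finitely presented over $W$ [RG]. So it descends to a flat integral scheme $Z_0$ over $S_0=\operatorname{Spec}R$, for a finitely generated subring $R\subset W$. The inverse image of $D$ descends to a closed subset $D_0$. If $D_0=Z_0$ there is no condition to impose, and we replace $D_0$ by the empty set.

Blow up $D_0$ and apply (a), then (b). Since $W$ is an a.i.c. valuation ring, $\operatorname{Spec}W\to S_0$ lifts to $S_1$, to the log blow-up, and to the Kummer extension. By base change we get a log smooth saturated $W$-scheme. It is toroidal by the chart theorem ([Og], IV.3.3.1), and the inverse image of $D$ in it is monomial. It is proper over $Z$, and it is surjective because it covers the generic fiber.

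These data extend from $W$ to $V/I$, for some finitely generated ideal $I\subset\mathfrak p$. Taking the disjoint union over the components $Z$ gives an elementary $V$-scheme that is proper and surjective over $Y$.

Apply this successively to the coskeleta. We obtain an $m$-truncated hypercovering of $X_V$ of the required kind. It descends to an affine $S$-scheme $\operatorname{Spec}R_V$ of finite type, with $R_V\subset V$, and we extend it by its coskeleton.

The Zariski–Riemann space of $\bar K$ over $S$ is quasi-compact. So finitely many of the rings $R_V$ have the property that each $V$ contains one of them. Compactify their spectra over $S$, and let $S'$ be the closure of $\operatorname{Spec}\bar K$ in the product. The inverse images of the $\operatorname{Spec}R_V$ cover $S'$, since every point of $S'$ is the center of some $V$. ∎

*Proof of 4.1.*

*Step 1. We may assume that the coefficients are constant, and that $S$ is integral and of finite type over $\mathbf Z$.*

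By 1.3, a given $\mathcal F$ is built by finite limits from finitely many sheaves $\pi_*A$, with $\pi:X'\to X$ finite. Apply the constant case to the disjoint union of $X$ and the $X'$. The sheaf $\psi_x(\pi_*A)$ is the product of the $\psi_{x'}(A)$ over the points $x'$ above $x$. This gives (i) and (ii). It also gives (iii), once the $X_\alpha$ are so fine that $\pi$ is finite étale over them up to universal homeomorphism, and the strata of $X'$ are open and closed in their inverse images.

Next, replace $S$ by its reduced irreducible components. Then $f$ comes by a dominant base change from a morphism to an integral scheme $S_0$ of finite type over $\mathbf Z$. The strict transform of a modification of $S_0$ is a modification of $S$, and (i)–(iii) together are stable under base change.

Let $d$ bound the dimensions of the fibers of $f$, and put $n=2d+2$. By a theorem of Gabber ([O2], 3.1), all Milnor tubes of all base changes of $f$ have cohomological dimension $\le2d$ for torsion sheaves. (The reference treats sheaves coming from the total space. A constructible sheaf on a tube is a direct summand of such a sheaf, since it descends to an étale affine $u$ and is then a summand of its own $u^*u_!$.) By 1.5 (2), it suffices to prove (i) and (iii) for $n$-truncated $A$.

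*Step 2. Proof of* (i).

Apply 4.2 with $m=n+1$. Over each $U$, the sheaf $A$ is a finite limit of direct images of $A$ from elementary schemes. By 3.7 (1) and 2.3 (1), it is adapted over $S'$ to a stratification that depends neither on $\Sigma$ nor on $A$.

By flattening [RG], there is an integral modification of $S$ over which the strict transform $S''$ of $S'$ is finite and surjective. Replace $S$ by this modification. Stratify it so that the strata of $S''$ are open and closed in the inverse image of each $S_\beta$. Then (i) follows from 2.3 (2).

*Step 3. Proof of* (ii).

By (i) and 1.5 (4), it suffices to show that the stalks $\psi_x(A)_t$ are $\Sigma$-finite. By goodness we may assume that $T$ is the spectrum of an a.i.c. valuation ring with generic point $t$. Let $A$ be $n'$-truncated, and apply 4.2 with $m=n'+1$. The scheme $T$ lifts to one of the $U$. By (2.3.1), $\psi_x(A)_t$ is a finite limit of spaces $\Gamma(Y_x,j_*A)$, with $Y$ elementary and proper over $X_T$. These are $\Sigma$-finite by 3.7 (3) and 1.5 (3).

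*Step 4. Proof of* (iii).

The idea is to make $x$ a point of the base. The question is local, so let $X$ be closed in $B=\mathbf A^e_S$. Apply 4.2, with $m=n+1$, to $X\times_SB\to B$ and to the graph $D$ of $X\to B$. We get an alteration $B'\to B$. Give it a stratification as in 3.7 that refines the inverse image of $(S_\beta)$.

Let $T$ be a test scheme over $B'$ that is an a.i.c. domain, with generic point $\eta$. By 3.7 (2), proper base change and 2.3 (1), the sheaf $i_*i^*j_*A$ on $X_T$ is adapted. As $D_T\to T$ is a closed immersion, this implies:

$(*)$ *The specialization maps of $j_*A|D_T$ along the strata of $T$ are equivalences.*

We may assume that the $S_\beta$ are normal. Let $S_\beta^\nu$ be the normalization of the closure of $S_\beta$. Let $Z$ run through the normalizations of the irreducible components of the closures of the strata of $B'$, each with its induced stratification. Choose $(X_\alpha)$ so that over each $X_\alpha$:

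- the strata of each $Z$ are flat;
- each $S^\nu_\beta\times_SX_\alpha$ is finite étale up to universal homeomorphism.

The components of $S_\beta\times_SS_{(s)}$ correspond to the points of $S_\beta^\nu$ above $s$. So, for $x_1$ and $x$ as in (iii), with images $s_1$ and $s$, the second condition gives a bijection
$$\pi_0(S_\beta\times_SS_{(s_1)})\xrightarrow{\sim}\pi_0(S_\beta\times_SS_{(s)}). \tag{4.1.1}$$
Suppose that $t$ lies over $S_\beta$. By (i), the truth of (iii) depends only on the component that contains $t$.

Since $B\to S$ is smooth, $t$ lifts to $B_{(x)}$. It lifts further to a point $t'$ of $Z\times_BB_{(x)}$, for some $Z$ whose generic point lies in the same stratum of $B'$ as $t'$. By properness, $t'$ specializes to a point $z$ above $x$. By flatness, $x_1$ lifts to a generization $z_1$ of $z$ in the stratum of $z$.

Let $T$ be the absolute integral closure of $Z_{(z)}$. By $(*)$ and goodness, (iii) holds with $t$ replaced by the generic point $\eta$ of $T$. Now $\eta$ specializes to $t'$ over $S_\beta$. So $\eta$ and $t$ lie in the same component on the right side of (4.1.1), hence also on the left side. This proves (iii). ∎

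**Remark 4.3.** Applied to Eilenberg–MacLane sheaves, 4.1 gives back the base change theorem of [O2] and its uniformity for the constant sheaves $\mathbf Z/n$ [It]. Assertions (i)–(iii) also express, on stalks, constructibility on the vanishing topos. For $\Sigma=p'$, with $p$ the characteristic of $x$, they give together with (2.2.1) the theorem of the introduction. The modification cannot be omitted ([O2], §11).

## 5. Application to finiteness of homotopy types

**Theorem 5.1.** *Let $f:X\to S$ be of finite type, with $S$ noetherian. There are finitely many schemes $N_1,\dots,N_r$ with the following property. Let $V$ be a strictly henselian valuation ring over $S$, of residue characteristic $p$. Then every Milnor fiber of $X_V\to\operatorname{Spec}V$ at a point of the closed fiber has the $p'$-homotopy type of one of the $N_i$.*

*Proof.* We may assume that $S$ is integral and of finite type over $\mathbf Z$. The Milnor fiber $M(x,t)$ keeps its homotopy type if we replace $\operatorname{Spec}V$ by the absolute integral closure of the closure of $t$. After this, $\operatorname{Spec}V$ lifts to any modification of $S$. So we may assume that the conclusions of 4.1 hold, with the stratifications of Step 4. By (i), it remains to count the $p'$-homotopy types of the tubes $N(x,t)$ of $f$ itself.

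Let $x$ lie in $X_\alpha$ and $t$ over $S_\beta$. By (i) we may move $t$ to the generic point of its component in $S_\beta\times_SS_{(s)}$. By (4.1.1) and (iii) we may then move $x$ to a generic point of $X_\alpha$. Up to isomorphism, only finitely many such pairs remain. ∎

Let $k$ be an algebraically closed field of characteristic $p$, and take $\Sigma=p'$. For a function $g$ on a $k$-scheme, vanishing at a point $x$, "the Milnor fiber" of $g$ is $M(x,t)$ with $t$ the geometric generic point of $(\mathbf A^1_k)_{(0)}$. We shall realize links and affine varieties as Milnor fibers.

**Lemma 5.2.** *Let $Z$ be of finite type over $k$, $z$ a geometric point of $Z$, and $e$ a function on $Z$. Let $M$ be the Milnor fiber at $(z,0)$ of the function $ey$ on $Z\times\mathbf A^1$. Then $M\to Z_{(z)}[1/e]$ is a $p'$-equivalence.*

*Proof.* The map on sections of $A$ is the stalk at $z$ of a map of sheaves on $Z$. Its source is the direct image of $A$ from $Z[1/e]$. Its target is the restriction to $Z\times0$ of the direct image of $A$ from the geometric generic fiber of $ey$. By 1.2 (b) and (d), both satisfy descent for proper hypercoverings of $Z$. By [dJ], we may therefore assume that $Z$ is smooth and that $e$ is either zero or a unit times a monomial $x_1^{a_1}\cdots x_r^{a_r}$ in parameters at $z$, with all $a_i>0$.

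The first case is trivial. In the second, absorb the unit into $y$, so that the function is $x^ay$. After a Kummer extension of the base and saturation, it becomes toroidal. The saturation is finite, is an isomorphism on the generic fiber, and has a single point above $(z,0)$. By 3.2, $M$ is a $\Sigma$-torus with coordinates $x_1,\dots,x_r$. By 1.6 (a), so is $Z_{(z)}[1/e]$. ∎

**Corollary 5.3.** *Fix $n$ and $d$. There is an integer $r$ such that, for each $p$, the schemes listed below have at most $r$ distinct $p'$-homotopy types. Here $k$ is any algebraically closed field of characteristic $p$, $Z\subset\mathbf A^n_k$ is defined by equations of degree $\le d$, and $z\in Z(k)$.*

(a) *The Milnor fibers at $z$ of the polynomials of degree $\le d$ on $Z$ that vanish at $z$.*

(b) *The links $Z_{(z)}-\{z\}$.*

(c) *The schemes $Z$.*

*Proof.* For (a), apply 5.1 to the universal family of these data over $\mathbf Z$, adding the value of the polynomial as a coordinate of the base.

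For (b), take $z=0$. Let $M$ be the Milnor fiber at $(0,0)$ of $\sum x_iy_i$ on $Z\times\mathbf A^n$. Blow up $z$ in $Z$, and let $E$ be the exceptional fiber. By proper base change, $\Gamma(Z_{(z)}-\{z\},A)$ and $\Gamma(M,A)$ are the sections of two sheaves on $E$. Locally on the blow-up, after a linear change of the $y_i$, the function is $ey_1$, with $e$ an equation of $E$. By 5.2 and smooth base change the two sheaves agree. So $M\to Z_{(z)}-\{z\}$ is a $p'$-equivalence, and (a) applies.

For (c), homogenize the equations to obtain $\bar Z\subset\mathbf P^n$. Let $M$ be the Milnor fiber of the homogenizing variable $x_0$ at the vertex of the cone over $\bar Z$. The total space of $\mathcal O_{\bar Z}(-1)$ is proper over the cone, with fiber $\bar Z$ at the vertex. Locally on it $x_0=ey$, with $e$ an equation of the hyperplane at infinity. The same argument shows that $M\to Z$ is a $p'$-equivalence. ∎

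## 6. Products and joins

The next statement is a non-abelian form of the Künneth formula of Illusie ([I2], 2.3). The argument is that of Zheng's appendix to that paper.

**Proposition 6.1.** *Let $f_i:X_i\to S$ $(i=1,2)$ be morphisms for which every $A$ is good and the $\psi_x(A)$ are $\Sigma$-constructible. Then every $A$ is good on $X_1\times_SX_2$. For $x$ above $(x_1,x_2)$, the projections give*
$$h(M(x,t))\xrightarrow{\sim}h(M(x_1,t))\times h(M(x_2,t)).$$

*Proof.* Let $T$ be a test scheme and put $\mathcal K=\psi_{x_1}(A)$. Apply the goodness of $A$ on $X_1$ to the local morphism $(X_{2,T})_{(x_2)}\to T$. This gives $\psi_x(A)=\psi_{x_2}(f_2^*\mathcal K)$.

For $\pi:T'\to T$ finite, $\psi_{x_2}(f_2^*\pi_*A')$ is the direct image by $\pi$ of the corresponding sheaves $\psi(A')$ on the components of $T'$. So it commutes with base change. By 1.3, $f_2^*\mathcal K$ is good. Hence $A$ is good on the product, and by (2.2.1) the natural map
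$$\Gamma\bigl(M(x_2,t),\Gamma(M(x_1,t),A)\bigr)\to\Gamma(M(x,t),A)$$
is an equivalence. Its source is the space of maps from $h(M(x_1,t))\times h(M(x_2,t))$ to $A$. ∎

**6.2.** Let $k$ and $\Sigma=p'$ be as in 5.2. Put $R=(\mathbf A^1_k)_{(0)}$, and let $\tilde\eta$ be the spectrum of the maximal tame extension of its function field. It is $\Sigma$-contractible.

Let $f:X\to\mathbf A^1_k$ be of finite type, and let $x\in X(k)$ be a zero of $f$, with Milnor fiber $M$. Every modification of $\mathbf A^1_k$ has a section, so 4.1 holds for $f$ itself. We say that $f$ is *tame* at $x$ if
$$M\to\tilde M:=X_{(x)}\times_R\tilde\eta$$
is a $\Sigma$-equivalence. Equivalently, each $\psi_x(A)$ is constant on $\tilde\eta$. This is automatic in characteristic $0$.

**Proposition 6.3.** *The functions in 5.3 (a) are tame if $p$ exceeds a bound that depends only on $n$ and $d$.*

*Proof.* Apply 4.2 to the universal family $X\to S$, with $m$ as in Step 2 of 4.1. By noetherian induction there is an integer $\delta$ such that every fiber of $S'\to S$ has a point of degree $\le\delta$. Let $T$ be the normalization of $R$ in $\tilde\eta$. Every finite extension of the field of $\tilde\eta$ has degree a power of $p$. So for $p>\delta$ the morphism $T\to S$ lifts to $S'$, and then to some $U$.

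The assumptions of 3.3 can be met over $T$ in each toric chart. By 3.4 and 2.4, the direct images of $\mathcal E_F$ from the fibers over $\tilde\eta$ and over $t$ agree along the closed fiber. By 3.5 the same holds for $A$ on each elementary term. It then holds on $X$, for $A$ suitably truncated, by proper base change and descent. We conclude by 1.5 (2), since $M$ and $\tilde M$ are limits of affine varieties of dimension $\le n$ over fields of $\Sigma$-cohomological dimension $0$. ∎

The *join* $K_1*K_2$ of two pro-$\Sigma$-finite spaces is the pushout of $K_1\leftarrow K_1\times K_2\to K_2$ in pro-$\Sigma$-finite spaces.

**Theorem 6.4.** *For $i=1,2$, let $f_i:X_i\to\mathbf A^1_k$ be tame at $x_i$, with Milnor fiber $M_i$. Let $M$ be the Milnor fiber of $f_1\oplus f_2$ at $x=(x_1,x_2)$. Then $h(M)\simeq h(M_1)*h(M_2)$.*

*Proof.* Let $T=(\mathbf A^2_k)_{(0)}$, with coordinates $u_1,u_2$, and let $\mathcal G=\psi_x(A)$ for $f_1\times f_2$. For a $T$-scheme $Y$, write $\mathcal X_Y=(X_1\times X_2)_{(x)}\times_TY$. All the schemes $Y$ below are pro-étale over $T$ up to universal homeomorphism, so that $\Gamma(\mathcal X_Y,A)=\Gamma(Y,\mathcal G)$.

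We have $M=\mathcal X_C$, where $C$ is the Milnor fiber of $u_1+u_2$. It meets $\{u_i=0\}$ in a single point $c_i$. Put $C^\circ=C-\{c_1,c_2\}$, $D_i=C_{(c_i)}$ and $D_i^\circ=D_i-\{c_i\}$.

First, $u_1/(u_1+u_2):C^\circ\to\mathbf P^1-\{0,1,\infty\}$ is a $\Sigma$-equivalence. To see this, blow up the origin of $T$ and compare the direct images of $A$ on the exceptional line, as in 5.3. Their stalks agree by 3.2.

By Grothendieck's description of the prime-to-$p$ fundamental group of the punctured line, $h(C^\circ)$ is therefore the wedge of $h(D_1^\circ)$ and $h(D_2^\circ)$. More precisely, let $\tilde C$ and $\tilde D_i$ be the universal pro-$\Sigma$ coverings of $C^\circ$ and $D_i^\circ$. They are $\Sigma$-contractible, and the wedge is formed by means of suitable lifts $\tilde D_i\to\tilde C$.

Lift $u_1$ and $u_2$ to morphisms $\tilde C\to\tilde\eta$. Apply 6.1 to the base changes of $f_1$ and $f_2$ to $\mathbf A^2$. By its proof and the tameness of $f_1$, then of $f_2$, the sheaf $\mathcal G$ is constant on $\tilde C$. So $\mathcal G|C^\circ$ is the inverse image of a fibration of $\Sigma$-finite spaces, and its sections can be computed on the wedge:
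$$\Gamma(C^\circ,\mathcal G)=\Gamma(D_1^\circ,\mathcal G)\times_{\Gamma(\tilde C,\mathcal G)}\Gamma(D_2^\circ,\mathcal G).$$
Here $\Gamma(\tilde C,\mathcal G)$ is identified with $\Gamma(\tilde D_i,\mathcal G)$. Gluing in the two points $c_i$, we obtain
$$\Gamma(C,\mathcal G)=\Gamma(D_1,\mathcal G)\times_{\Gamma(\tilde C,\mathcal G)}\Gamma(D_2,\mathcal G),$$
functorially in $A$. In other words, $h(M)$ is the pushout of
$$h(\mathcal X_{D_1})\leftarrow h(\mathcal X_{\tilde D_1})\simeq h(\mathcal X_{\tilde C})\simeq h(\mathcal X_{\tilde D_2})\to h(\mathcal X_{D_2}). \tag{6.4.1}$$

By 6.1 and tameness, the projections identify $h(\mathcal X_{\tilde C})$ with $h(\tilde M_1)\times h(\tilde M_2)$. Since $u_2$ is a unit on $D_1$, the morphism $u_2:\tilde D_1\to\tilde\eta$ factors through $D_1$. This gives a compatible morphism $\mathcal X_{D_1}\to\tilde M_2$. It is a $\Sigma$-equivalence by 6.1 at $c_1$, because the Milnor fiber of $f_1$ over the closed point is strictly local. The same holds with the indices exchanged. So (6.4.1) is the diagram that defines the join. ∎

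**Remark 6.5.** The singularities in 6.4 need not be isolated, but tameness cannot be dropped. Take $f_1=x^p+x^{p+1}$ and $f_2=y^p+y^{2p+1}$. Each $M_i$ consists of $p$ points, so the join is a wedge of $(p-1)^2$ circles. The two vanishing cycles groups have rank $p-1$ and Swan conductors $1$ and $p+1$. By ([I2], 4.7, 5.12), $H^1(M,\mathbf Z/\ell)$ has rank $p(p-1)$.
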